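\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand\1{{\mathds 1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rd}{\mathrm d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cs}{c_{\rm sc}}
\newcommand{\es}{e_{\rm sc}}
\DeclareMathOperator{\Tr}{Tr}

\title[The fluid phase of the NLS equation for orthonormal functions]{The fluid phase of the nonlinear Schr\"odinger equation for orthonormal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension $d\geq2$, the uniform Fermi gas is the exact ground state of a class of focusing nonlinear Schr\"odinger functionals for $N\to\infty$ orthonormal functions. As a consequence, the Gagliardo--Nirenberg inequalities which join the Berezin--Li--Yau inequality ($p=0$) to the Lieb--Thirring conjecture ($p=1+2/d$) hold with the sharp semi-classical constant up to a critical exponent $p_*(d)$, which is positive if and only if $d\geq2$. The density converges to a constant below $p_*(d)$ and stays inhomogeneous above it. Both phases occur in the plane. For $1<p<p_*(d)$ we prove the binding conjecture of Gontier, Lewin and Nazar for all large $N$.
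\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection{The Fermi gas and the Lieb--Thirring conjecture}

A system of $N$ fermions in a mean field is described by functions $u_1,\dots,u_N\in H^1(\R^d,\mathbb C)$ which are orthonormal in $L^2(\R^d)$. Throughout the paper we write
\[
\rho=\sum_{n=1}^N|u_n|^2,\qquad T=\sum_{n=1}^N\int_{\R^d}|\nabla u_n|^2,\qquad q=1+\frac2d .
\]
A local attraction is given by a \emph{focusing nonlinearity}, by which we mean a continuous convex function $F$ on $[0,\infty)$, of class $C^2$ on $(0,\infty)$, with $F(0)=0$. The ground state energy is
\begin{equation}\label{eq:J}
\boxed{J(N)=\inf_{\langle u_j,u_k\rangle=\delta_{jk}}\cE(u_1,\dots,u_N),\qquad \cE=T-\int_{\R^d}F(\rho),}
\end{equation}
and the associated equation is the nonlinear Schr\"odinger (NLS) system $(-\Delta-F'(\rho))u_n=\mu_nu_n$.

The simplest candidate for large $N$ is a drop of the free Fermi gas. At density $r$ this gas has the kinetic energy $\cs r^q$ per unit volume, where
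\[
\cs=\frac{4\pi^2d}{d+2}\Big(\frac d{|\mathbb S^{d-1}|}\Big)^{2/d}.
\]
Its best energy per particle is therefore
\begin{equation}\label{eq:esc}
\es=\inf_{r>0}\frac{\cs r^q-F(r)}r .
\end{equation}
The question is whether the particles can do better by forming a microscopic pattern.

Gontier, Lewin and Nazar~\cite{GLN} studied the case $F(r)=r^p/p$ with $1<p<q$. They conjectured that, for $p<2$, the binding inequalities
\begin{equation}\label{eq:binding}
J(N)<J(K)+J(N-K),\qquad K=1,\dots,N-1,
\end{equation}
always hold. These imply that $J(N)$ has a minimiser. They proved~\eqref{eq:binding} for all $N$ when $p$ is not too large, and for infinitely many $N$ in general. They also predicted that, as $N\to\infty$, the density of a minimiser becomes constant in dimensions $d\geq3$, and periodic but not constant in dimensions $d=1,2$.

The first prediction is motivated by the Lieb--Thirring inequality
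\begin{equation}\label{eq:LT}
T\geq c_{\rm LT}\int_{\R^d}\rho^q
\end{equation}
and by the conjecture~\cite{LT} that its best constant is $c_{\rm LT}=\cs$ for $d\geq3$. There has been much recent progress on sharp Lieb--Thirring constants~\cite{RS,OAI,FI,CDL}. Read and Schulz~\cite{RS} found $c_{\rm LT}$ for $d=1$ and showed that $c_{\rm LT}\geq(3/4)^{1/d}\cs$. The equality $c_{\rm LT}=\cs$ is proved in~\cite{CDL} for all sufficiently large $d$. It is open for $d=3$ and false for $d=1,2$. The bounds of Nam~\cite{Nam} and of Seiringer and Solovej~\cite{SS} have a constant close to $\cs$, but their gradient errors are too large to exclude a microscopic pattern. To our knowledge, in dimensions two and three no strictly convex $F$ was known for which a drop of the Fermi gas is optimal.

\subsection{Existence of a fluid phase: main results}

We measure the oscillations of a function $f\in L^1(\R^d)$ at the microscopic scale by
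\[
\cP(f)=\int_{|z|<1}\|f(\cdot+z)-f\|_{L^1}\,\rd z .
\]
For the characteristic function of a set this is a non-local perimeter. A sequence of orthonormal systems with $N\to\infty$ (possibly along a subsequence) is called \emph{almost minimising} if $\cE=J(N)+o(N)$. We denote its densities by $\rho_N$.

\begin{definition}[The two phases]\label{def:phases}
We say that $F$ is in the \emph{fluid phase} if the infimum in~\eqref{eq:esc} is attained at some $\rho_*>0$ and the following two properties hold.
\begin{itemize}
\item[(a)] There are $c,C>0$ such that, for all $N\geq1$,
\[
cN^{1-\frac1d}\leq J(N)-\es N\leq CN^{1-\frac1d}.
\]
\item[(b)] For every almost minimising sequence there are sets $\Omega_N$ with
\[
\|\rho_N-\rho_*\1_{\Omega_N}\|_{L^1}+\cP(\1_{\Omega_N})=o(N),
\]
and points $x_N$ such that $\rho_N(x_N+\cdot)\to\rho_*$ in $L^1_{\rm loc}(\R^d)$.
\end{itemize}
We say that $F$ is in the \emph{inhomogeneous phase} if $\limsup J(N)/N<\es$ and if $\liminf\cP(\rho_N)/N>0$ for every almost minimising sequence.
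\end{definition}

In the fluid phase we have $\cP(\rho_N)/N\to0$, so this quantity is an order parameter. Our main result is that the fluid phase exists in all dimensions $d\geq2$.

\begin{theorem}[The Fermi gas is a ground state]\label{thm:main}
For every $d\geq2$ there are $\theta>0$ and $0<\delta<1$ with the following property. Let $F$ be a focusing nonlinearity for which the infimum in~\eqref{eq:esc} is attained at some $\rho_*>0$. If
\begin{equation}\label{eq:hyp}
F''(r)\leq\theta\,r^{q-2}\qquad\text{for all } r\geq\delta\rho_*,
\end{equation}
then $F$ is in the fluid phase.
\end{theorem}

No bound on $F''$ is required below $\delta\rho_*$. This is essential: if~\eqref{eq:hyp} held on all of $(0,\infty)$ with a small $\theta$, then $\cs r^q-F(r)$ would be strictly convex and the infimum in~\eqref{eq:esc} would not be attained.

Next we consider pure powers. The family studied in~\cite{GLN} remains focusing for $p<1$, provided that the sign is changed:
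\begin{equation}\label{eq:Fp}
F_p(r)=\operatorname{sgn}(p-1)\,\frac{r^p}p,\qquad 0<p<q,\quad p\neq1.
\end{equation}
We leave aside the value $p=1$, which corresponds to the logarithmic equation of~\cite{CGLY}. For $F_p$ one finds
\begin{equation}\label{eq:rhostar}
\rho_*=\Big(\frac{d|p-1|}{2p\,\cs}\Big)^{\frac1{q-p}},\qquad \es=\cs\,\rho_*^{2/d}\,\frac{p-q}{p-1}.
\end{equation}
After optimising over dilations, the bound $\cE\geq\es N$ becomes the Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:GN}
\boxed{T\geq\cs\,N\left(\frac1N\int_{\R^d}\rho^p\right)^{\frac2{d(p-1)}}.}
\end{equation}
Large drops of the Fermi gas show that $\cs$ cannot be replaced by a larger constant. At $p=q$, inequality~\eqref{eq:GN} is the Lieb--Thirring conjecture. In the limit $p\to0$ it is the inequality $T\geq\cs N^q|\{\rho>0\}|^{-2/d}$ of Berezin~\cite{Ber} and Li--Yau~\cite{LY}.

\begin{theorem}[Sharp Gagliardo--Nirenberg inequalities]\label{thm:GN}
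For every $d\geq1$ there is $p_*(d)\in[0,q]$ such that~\eqref{eq:GN} holds for all finite orthonormal systems when $0<p<p_*(d)$, and fails for some system when $p_*(d)<p<q$. Moreover:
\begin{itemize}
\item[(i)] $p_*(d)>0$ for every $d\geq2$;
\item[(ii)] $p_*(1)=0$ and $p_*(2)<9/5$;
\item[(iii)] $p_*(d)=q$ if and only if $c_{\rm LT}=\cs$.
\end{itemize}
\end{theorem}

\subsection{The large--$N$ limit}

The exponent $p_*(d)$ separates the two phases.

\begin{theorem}[Below the critical exponent]\label{thm:below}
If $0<p<p_*(d)$, then $F_p$ is in the fluid phase. If in addition $p>1$, then for all sufficiently large $N$ the binding inequalities~\eqref{eq:binding} hold and $J(N)$ has a minimiser.
\end{theorem}

\begin{theorem}[Above the critical exponent]\label{thm:above}
If $p_*(d)<p<q$, then $F_p$ is in the inhomogeneous phase. If in addition $d=2$, then along any almost minimising sequence $\rho_N$ is not radial about any point, for $N$ large enough.
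\end{theorem}

These statements have three consequences.

First, since $0<p_*(2)<9/5$, the planar model has a \textbf{phase transition}. For $9/5\leq p<2$, all minimisers with many particles break rotational symmetry. This symmetry breaking was suggested by the simulations for small $N$ in~\cite{GLN}.

Second, in a given dimension $d\geq3$, property (b) holds for all $1<p<q$ if and only if $c_{\rm LT}=\cs$. In this sense the prediction of~\cite{GLN} is \textbf{equivalent to the Lieb--Thirring conjecture}.

Third, by~\cite{CDL} we have $p_*(d)=q$ for all large $d$. In these dimensions the density converges to $\rho_*$, and~\eqref{eq:binding} holds for all large $N$, in the whole range $1<p<q$.

\subsection{Comments and ideas of proof}

Let us first say what is not proved here. Our constants $\theta$ and $\delta$ are computable but small, and so is the resulting lower bound on $p_*(d)$. \emph{We do not reach the range $p>1$ of~\cite{GLN} in dimensions two and three}: whether $p_*(3)>1$ remains open. Nor do we show that the density is periodic in the inhomogeneous phase. See~\cite{FGL1,FGL2} for the corresponding question about Lieb--Thirring optimisers. Theorem~\ref{thm:main} does apply, however, to nonlinearities which are cubic at low density, as we show in Section~\ref{sec:sat}.

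The proof of Theorem~\ref{thm:main} rests on the fact that \textbf{a fixed fraction of the bound $T\geq\cs\int\rho^q$ is true in every dimension $d\geq2$}. More precisely, if the $u_n$ vanish outside a set $\Omega$ of finite measure, then
\begin{equation}\label{eq:fraction}
T\geq\kappa\,\cs\int_{\R^d}\rho^q+(1-\kappa)\,\cs\frac{N^q}{|\Omega|^{2/d}}
\end{equation}
for some $\kappa=\kappa(d)>0$. This is~\eqref{eq:D4} below, after a dilation which makes $N=\rho_0|\Omega|$. In contrast with the improvements of the Berezin--Li--Yau inequality in~\cite{Mel,KVW}, the remainder measures how far $\rho$ is from being constant.

The condition $d\geq2$ enters through the inequality of Frank, Lewin, Lieb and Seiringer~\cite{FLLS} for perturbations of the infinite Fermi sea. It cannot be applied directly. Its constant is not sharp, and regarding the vacuum around the drop as a perturbation of the sea produces an error proportional to the volume of this vacuum. We therefore fill $\R^d\setminus\Omega$ with the Fermi gas. The cost is the non-local perimeter of $\Omega$, and the key observation is that this perimeter is itself bounded by the deficit in the Berezin--Li--Yau inequality.

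To remove the support condition we cut off the region of low density, using a function of $\rho$ as in~\cite{SS}. The localisation error is a small multiple of the same deficit, so nothing is lost in the leading constant. The failure of~\eqref{eq:GN} for $d=1$ is the Peierls instability~\cite{Pei}.

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:GN}, \ref{thm:below} and~\ref{thm:above}}

\subsection{Notation and preliminaries}

If $u_n=a^{d/2}\tilde u_n(a\,\cdot)$, then the energy of the $u_n$ is $a^2$ times the energy of the $\tilde u_n$ for the nonlinearity $a^{-d-2}F(a^dr)$. This change preserves~\eqref{eq:hyp} and divides $\rho_*$ by $a^d$. The triangle inequality gives, for every integer $n\geq1$,
\begin{equation}\label{eq:dil}
\int_{|z|<n}\|f(\cdot+z)-f\|_{L^1}\,\rd z\leq n^{d+1}\cP(f),
\end{equation}
so Definition~\ref{def:phases} is not affected either. When convenient we may thus assume that $\rho_*$ equals
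\[
\rho_0:=(2\pi)^{-d}|\mathbb S^{d-1}|/d .
\]
Let $h=-\Delta-1$, $\Pi^-=\1(h<0)$ and $\Pi^+=1-\Pi^-$. We write $h_\pm\geq0$ for the positive and negative parts of $h$, and also for their symbols. The projection $\Pi^-$ has the constant density $\rho_0$, and $h_-$ has the constant density $L:=2\rho_0/(d+2)$. The tangent to $\cs r^q$ at $\rho_0$ is $r-L$. Hence
\[
\cT(r):=\cs r^q-r+L
\]
is convex and non-negative, and it vanishes only at $\rho_0$, where $\cT''>0$.

For a non-negative operator $A=\sum_n|v_n\rangle\langle v_n|$ we set $\rho_A=\sum_n|v_n|^2$ and $\tau_A=\sum_n|\nabla v_n|^2$. Traces are understood in the sense of quadratic forms, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. Recall that~\eqref{eq:LT} extends to $\int\tau_A\geq c_{\rm LT}\int\rho_A^q$ for $0\leq A\leq1$. We use the following version at positive density.

\begin{theorem}[{\cite[Thm.~2.1]{FLLS}}]\label{thm:FLLS}
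Let $d\geq2$. Let $Q$ be self-adjoint with $-\Pi^-\leq Q\leq\Pi^+$, and set $Q^{\pm\pm}=\Pi^\pm Q\Pi^\pm$. If $\Tr|h|(Q^{++}-Q^{--})$ is finite, then $Q$ is locally trace-class, and its density $\rho_Q$ satisfies
\[
\int_{\R^d}\cT(\rho_0+\rho_Q)\leq C\Tr|h|(Q^{++}-Q^{--})
\]
with a constant depending only on $d$.
\end{theorem}

\subsection{A Berezin--Li--Yau inequality with remainder}

In this subsection and the next, all constants depend only on $d$.

\begin{proposition}[Control by the deficit]\label{prop:deficit}
Let $d\geq2$ and let $\Omega\subset\R^d$ be measurable with $|\Omega|<\infty$. Let $A$ be a finite-rank operator with range in $H^1(\R^d)$ and $0\leq A\leq\1_\Omega$. Then
\[
\cD:=\Tr(hA)+L|\Omega|
\]
satisfies
\begin{align}
\cP(\1_\Omega)&\leq C\cD,\label{eq:D1}\\
\int_\Omega(\sqrt{\rho_A}-\sqrt{\rho_0})^2&\leq C\cD,\label{eq:D2}\\
\int_S(\tau_A+\rho_A^q)&\leq C(\cD+|S|)\quad\text{for every measurable set }S,\label{eq:D3}\\
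\int_\Omega\cT(\rho_A)&\leq C\cD.\label{eq:D4}
\end{align}
\end{proposition}

\begin{proof}
Let $B=\1_\Omega-A$, so that $0\leq B\leq1$. Since $\Tr(h_-\1_\Omega)=L|\Omega|$, we have
\begin{equation}\label{eq:two}
\cD=\Tr(h_+A)+\Tr(h_-B),
\end{equation}
and both terms are non-negative. For $k\in\R^d$ put $a(k)=\min(|k|,1)$, and let
\[
I=(2\pi)^{-d}\int_{\R^d}a(k)^2\,|\widehat{\1_\Omega}(k)|^2\,\rd k,
\]
with the unitary Fourier transform. The function $|\1_\Omega(\cdot+z)-\1_\Omega|$ equals its square, and $\int_{|z|<1}|e^{ik\cdot z}-1|^2\rd z$ is comparable to $a(k)^2$. By Plancherel's formula, $I$ is therefore comparable to $\cP(\1_\Omega)$.

\subsubsection*{Step 1: The perimeter.}
Consider the Hilbert--Schmidt operator
\[
X=\Pi^+\1_\Omega\Pi^-=X_A+X_B,\qquad X_A=\Pi^+A\Pi^-,\quad X_B=\Pi^+B\Pi^-.
\]
Its kernel in Fourier space is $X(\xi,\eta)=(2\pi)^{-d/2}\widehat{\1_\Omega}(\xi-\eta)$ for $|\eta|<1<|\xi|$. From $A^2\leq A$, $B^2\leq B$ and~\eqref{eq:two} we obtain
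\[
\|h_+^{1/2}X_A\|_2^2+\|X_Bh_-^{1/2}\|_2^2\leq\cD.
\]
The kernels satisfy $|X|^2\leq2|X_A|^2+2|X_B|^2$ pointwise. It follows that
\[
(2\pi)^{-d}\int m(k)|\widehat{\1_\Omega}(k)|^2\rd k\leq2\cD,\qquad
m(k):=\int\min\big(h_+(\eta+k),h_-(\eta)\big)\,\rd\eta .
\]
Fix $k\neq0$ and write $a=a(k)$. The set of all $\eta$ with
\[
1-a/4\leq|\eta|^2\leq1-a/8,\qquad \eta\cdot k\geq|k|/2
\]
has measure at least $ca$. On this set $h_-(\eta)\geq a/8$ and $h_+(\eta+k)\geq|k|-a/4\geq a/8$. Thus $m(k)\geq ca(k)^2$ and $I\leq C\cD$, which is~\eqref{eq:D1}.

We will also need the upper bound
\begin{equation}\label{eq:X}
\big\|\min(h_+,1)^{1/2}X\big\|_2^2+\|Xh_-^{1/2}\|_2^2\leq CI\leq C\cD .
\end{equation}
To see it, note that the set $\{\eta:|\eta|<1<|\eta+k|\}$ has measure at most $Ca(k)$, and that on this set
\[
\min(h_+(\eta+k),1)+h_-(\eta)\leq\min\big(2,|\eta+k|^2-|\eta|^2\big)\leq3a(k).
\]

\subsubsection*{Step 2: Filling the vacuum.}
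Define
\[
\Gamma=A+\1_{\Omega^c}\Pi^-\1_{\Omega^c},\qquad\text{so that}\qquad 1-\Gamma=B+\1_{\Omega^c}\Pi^+\1_{\Omega^c}.
\]
Then $0\leq\Gamma\leq1$ and $\rho_\Gamma=\rho_A$ on $\Omega$. The sharp cut-off creates an infinite kinetic energy, so we remove the large momenta. Let
\[
P=\1(h<1),\qquad P^\perp=1-P,\qquad Q=P\Gamma P-\Pi^-.
\]
We have $-\Pi^-\leq Q\leq\Pi^+$. Using $\Pi^+\1_{\Omega^c}\Pi^-=-X$, we find
\begin{align*}
Q^{++}&=P(\Pi^+A\Pi^++XX^*)P,\\
-Q^{--}&=\Pi^-B\Pi^-+X^*X,\\
P^\perp\Gamma P^\perp&=P^\perp(A+XX^*)P^\perp .
\end{align*}
Since $h_+P+P^\perp=\min(h_+,1)$, it follows from~\eqref{eq:two} and~\eqref{eq:X} that
\[
\Tr|h|(Q^{++}-Q^{--})+\Tr(P^\perp\Gamma P^\perp)\leq C\cD .
\]
We have $\cT(r)\geq c(\sqrt r-\sqrt{\rho_0})^2$ for all $r\geq0$. Theorem~\ref{thm:FLLS} therefore yields
\begin{equation}\label{eq:lowhigh}
\int_{\R^d}\big(\sqrt{\rho_{P\Gamma P}}-\sqrt{\rho_0}\big)^2+\int_{\R^d}\rho_{P^\perp\Gamma P^\perp}\leq C\cD .
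\end{equation}
For a ball $E$ we have $\int_E\rho_\Gamma=\|\Gamma^{1/2}\1_E\|_2^2$. Insert $1=P+P^\perp$ between the two factors, use the triangle inequality, and let $E$ shrink to a Lebesgue point. This gives
\[
\big|\sqrt{\rho_\Gamma}-\sqrt{\rho_{P\Gamma P}}\big|\leq\sqrt{\rho_{P^\perp\Gamma P^\perp}}\qquad\text{a.e.}
\]
Together with~\eqref{eq:lowhigh}, this proves~\eqref{eq:D2}.

\subsubsection*{Step 3: Local bounds.}
Let $A'=P^\perp AP^\perp$. Since $PAP\leq P$, the functions $\rho_{PAP}$ and $\tau_{PAP}$ are bounded by a constant. Hence
\[
\rho_A\leq C+2\rho_{A'},\qquad\tau_A\leq C+2\tau_{A'} .
\]
On the range of $P^\perp$ we have $-\Delta\leq2h_+$, so that $c_{\rm LT}\int\rho_{A'}^q\leq\int\tau_{A'}\leq2\cD$. This proves~\eqref{eq:D3}.

Finally, $\cT(r)\leq C(\sqrt r-\sqrt{\rho_0})^2$ for $r\leq4\rho_0$, and $\cT(r)\leq\cs r^q$ for $r>4\rho_0$. The set $S=\Omega\cap\{\rho_A>4\rho_0\}$ has measure at most $C\cD$ by~\eqref{eq:D2}. Thus~\eqref{eq:D4} follows from~\eqref{eq:D2} and~\eqref{eq:D3}.
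\end{proof}

\subsection{Removing the support condition}

\begin{proposition}[Kinetic energy bound]\label{prop:master}
Let $d\geq2$. There are $0<\kappa\leq1/2$ and $0<\delta<1/(d+2)$ such that every finite orthonormal system satisfies
\begin{equation}\label{eq:master}
\boxed{T\geq\int_\Omega\big(\rho-L+\kappa\cT(\rho)\big)+\kappa\,\cP(\1_\Omega),\qquad\Omega=\{\rho>\delta\rho_0\}.}
\end{equation}
\end{proposition}

\begin{proof}
Let $0<\eps<1/4$, $\delta=\eps^2$ and $s=\sqrt{\rho/\rho_0}\in H^1(\R^d)$. Then $\Omega=\{s>\eps\}$ has finite measure. Define
\[
f(t)=\begin{cases}0&\text{for }t\leq\eps,\\ (t-\eps)/(1-2\eps)&\text{for }\eps\leq t\leq1/2,\\ t&\text{for }t\geq1/2.\end{cases}
\]
Let $\chi=f(s)/s$ on $\Omega$ and $\chi=0$ elsewhere, and set $A=\sum_n|\chi u_n\rangle\langle\chi u_n|$. We have $0\leq A\leq\chi^2\leq\1_\Omega$. The gradient of $\chi$ vanishes almost everywhere outside
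\[
S=\{\eps<s<1/2\},
\]
and the $u_n$ are bounded on $S$. Hence $\chi u_n\in H^1$ and Proposition~\ref{prop:deficit} applies to $A$.

With $\tau=\sum_n|\nabla u_n|^2$, a computation gives
\[
\tau_A=\chi^2\big(\tau-\rho_0|\nabla s|^2\big)+\rho_0f'(s)^2|\nabla s|^2 ,
\]
where the first bracket is non-negative by the Cauchy--Schwarz inequality. Thus $\tau\geq(1-4\eps)\tau_A$ on $S$, and $\tau\geq\tau_A$ almost everywhere outside $S$. By the definition of $\cD$,
\[
T\geq\int_\Omega(\rho_A-L)+\cD-4\eps\int_S\tau_A .
\]
On $\Omega\setminus S$ we have $\rho_A=\rho$. On $S$ we have $\rho-\eps\rho_0\leq\rho_A\leq\rho\leq\rho_0/4$. By~\eqref{eq:D2} we get $|S|\leq C\cD$, and then $\int_S\tau_A\leq C\cD$ by~\eqref{eq:D3}. These constants do not depend on $\eps$. For $\eps$ small enough we conclude that
\[
T-\int_\Omega(\rho-L)\geq(1-C\eps)\cD\geq\frac\cD2 .
\]
Since $\cT$ decreases on $[0,\rho_0]$, we have $\cT(\rho)\leq\cT(\rho_A)$ on $\Omega$. The result now follows from~\eqref{eq:D1} and~\eqref{eq:D4}.
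\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We first isolate the estimate which implies the fluid phase. Let $w(r)=\min\big(r,(r-\rho_0)^2\big)$. From now on the constants may depend on $F$.

\begin{lemma}[Coercivity implies the fluid phase]\label{lem:coer}
Assume that the infimum in~\eqref{eq:esc} is attained at $\rho_*=\rho_0$, and that every finite orthonormal system satisfies
\begin{equation}\label{eq:coer}
\int_{\R^d}w(\rho)+\cP(\1_\Omega)\leq C\cG,\qquad \cG:=\cE-\es N,\quad\Omega=\{\rho>\delta\rho_0\}.
\end{equation}
Then $F$ is in the fluid phase.
\end{lemma}

\begin{proof}
For the upper bound in (a) we use the trial states of~\cite[Sec.~2.7]{GLN}. Fix a real $\varphi\in C_c^\infty(\R^d)$ with $\int\varphi^2=1$ and let
\begin{equation}\label{eq:zeta}
\zeta=\big(\1_{[0,\ell]^d}*\varphi^2\big)^{1/2}.
\end{equation}
Then $|\nabla\zeta|\leq\|\nabla\varphi\|_{L^2}$, and $\zeta=\1_{[0,\ell]^d}$ outside a set of measure $O(\ell^{d-1})$. The $\ell\Z^d$-translates of $\zeta^2$ add up to $1$. Hence the functions $\ell^{-d/2}\zeta e^{ik\cdot x}$ are orthonormal when $k$ runs through a translate of $(2\pi/\ell)\Z^d$. Take $\ell^d=N/\rho_0$ and the $N$ points of $(2\pi/\ell)\Z^d$ closest to the origin. Then $\rho=\rho_0\zeta^2$ and $T=\cs\rho_0^q\ell^d+O(\ell^{d-1})$, so that $\cE=\es N+O(N^{1-1/d})$.

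Next, we have $\rho\leq Cw(\rho)$ outside $\Omega$, and $|\rho-\rho_0|\leq C\big(w(\rho)+\sqrt{w(\rho)}\big)$ on $\Omega$. Since $|\Omega|\leq N/(\delta\rho_0)$, we deduce from~\eqref{eq:coer} that
\begin{equation}\label{eq:L1}
\|\rho-\rho_0\1_\Omega\|_{L^1}\leq C\big(\cG+\sqrt{N\cG}\big).
\end{equation}
Thus either $\cG\geq cN$, or $|\Omega|\geq N/(2\rho_0)$. In the second case, let $n$ be the least integer for which the ball $B_n$ has volume at least $2|\Omega|$. Then $n\leq CN^{1/d}$, and~\eqref{eq:dil} gives
\[
n^{d+1}\cP(\1_\Omega)\geq2|B_n||\Omega|-2|\Omega|^2\geq|B_n||\Omega| .
\]
In both cases $\cG\geq cN^{1-1/d}$, which completes the proof of (a).

For an almost minimising sequence we have $\cG=o(N)$. The first part of (b) then follows from~\eqref{eq:coer} and~\eqref{eq:L1}. Moreover, for fixed $n$,
\[
\int_\Omega\int_{B_n}|\rho(y+x)-\rho_0|\,\rd x\,\rd y\leq|B_n|\,\|\rho-\rho_0\1_\Omega\|_{L^1}+\rho_0n^{d+1}\cP(\1_\Omega)=o(|\Omega|).
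\]
This remains true if $n\to\infty$ slowly enough. We take for $x_N$ a point $y\in\Omega$ at which the inner integral does not exceed its average.
\end{proof}

We can now prove Theorem~\ref{thm:main}. Take $\kappa$ and $\delta$ from Proposition~\ref{prop:master}, and let $\theta=\kappa\cs q(q-1)/2$. We may assume that $\rho_*=\rho_0$. The convex function $\Psi(r)=F(r)+\es r$ lies below $\cs r^q$ and touches it at $\rho_0$, so its tangent there is $r-L$. Condition~\eqref{eq:hyp} reads $\Psi''\leq\frac\kappa2\cT''$ on $[\delta\rho_0,\infty)$. Integrating twice from $\rho_0$, we find
\[
\Psi(r)\leq r-L+\frac\kappa2\cT(r)\qquad\text{for }r\geq\delta\rho_0 .
\]
In particular $\Psi(\delta\rho_0)\leq\delta\rho_0-L/2<0$. By convexity and $\Psi(0)=0$, we get $\Psi(r)\leq-cr$ on $[0,\delta\rho_0]$. Now~\eqref{eq:master} gives
\[
\cG=T-\int_{\R^d}\Psi(\rho)\geq c\int_{\Omega^c}\rho+\frac\kappa2\int_\Omega\cT(\rho)+\kappa\cP(\1_\Omega).
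\]
Since $\cT\geq cw$, this implies~\eqref{eq:coer}, and Lemma~\ref{lem:coer} concludes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:GN}}

For $p\in(0,q]\setminus\{1\}$ let
\[
\Phi_p(t)=t+\frac2d\,\frac{t^p-t}{p-1}.
\]
Then $\Phi_q(t)=t^q$ and, for $p<p'$,
\begin{equation}\label{eq:mono}
\Phi_{p'}(t)-\Phi_p(t)=\frac{2t}d\int_1^t\big(s^{p'-2}-s^{p-2}\big)\,\rd s\geq0 .
\end{equation}
By~\eqref{eq:rhostar} we have $F_p(r)+\es r=\cs\rho_*^q\Phi_p(r/\rho_*)$. By scaling, the bound $\cE\geq\es N$ for all systems is therefore equivalent to
\begin{equation}\label{eq:Phi}
T\geq\cs r^q\int_{\R^d}\Phi_p(\rho/r)\qquad\text{for all systems and all }r>0.
\end{equation}
Systems with $\int\rho^p=\infty$, which exist only for $p<1$, satisfy both~\eqref{eq:GN} and~\eqref{eq:Phi} trivially. For the others let $m=(N^{-1}\int\rho^p)^{1/(p-1)}$ and $t=m/r$. The right side of~\eqref{eq:Phi} equals $\cs Nm^{2/d}\Phi_p(t)/t^q$, and its maximum over $r$ is $\cs Nm^{2/d}$. Hence~\eqref{eq:Phi} is equivalent to the validity of~\eqref{eq:GN} for all systems.

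By~\eqref{eq:mono}, if~\eqref{eq:Phi} holds for one exponent, then it holds for all smaller ones. This proves the existence of $p_*(d)$. Letting $p\to q$ in~\eqref{eq:GN} also gives (iii).

To prove (i), note that for $r\geq\delta\rho_*$
\[
F_p''(r)=\frac{2p\,\cs}d\Big(\frac r{\rho_*}\Big)^{p-q}r^{q-2}\leq\frac{2p\,\cs}{d\,\delta^q}\,r^{q-2}.
\]
Thus Theorem~\ref{thm:main} applies for all sufficiently small $p>0$.

We turn to (ii). For $d=2$ we have $\cs=2\pi$. Take $N=1$ and
\begin{equation}\label{eq:bump}
u_1(x)=\frac2{\sqrt\pi}(1+|x|^2)^{-5/2}.
\end{equation}
Then $T=10/3$, while the right side of~\eqref{eq:GN} equals $2^{7/4}$ at $p=9/5$. As $(10/3)^4<2^7$, the inequality fails at $p=9/5$ and, by continuity, for slightly smaller $p$.

For $d=1$ we have $\rho_0=1/\pi$. Let $N=2n$ and $\ell=2\pi n$, let $\zeta$ be given by~\eqref{eq:zeta}, and let $\alpha$ be a continuous real function on $[0,1]$. The functions
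\[
\ell^{-1/2}\zeta(x)\big(\cos\alpha(k)\,e^{ikx}+\sin\alpha(k)\,e^{i(k-2)x}\big),\qquad k=\frac{j-1/2}n,\quad j=1,\dots,n,
\]
together with their complex conjugates, form an orthonormal system. Insert it in~\eqref{eq:Phi} with $r=\rho_0$, divide by $N$ and let $n\to\infty$. If~\eqref{eq:Phi} were true, we would obtain
\[
\frac13+4\int_0^1(1-k)\sin^2\alpha(k)\,\rd k\geq\frac1{3\pi}\int_0^\pi\Phi_p(1+\beta\cos2x)\,\rd x=\frac13+\frac p6\beta^2+O(\beta^3),
\]
where $\beta=\int_0^1\sin2\alpha$. Choose $\alpha(k)=\eps/(1-k+\eta)$ with $\eta>0$, and set $\Lambda=\log(1+1/\eta)$. As $\eps\to0$, the terms of order $\eps^2$ give $4\Lambda\geq\frac{2p}3\Lambda^2$. This is false for small $\eta$, whatever the value of $p>0$.\qed

\subsection{Proof of Theorem~\ref{thm:below}}

Since $p_*(1)=0$, we have $d\geq2$ and hence $p<2$.

\subsubsection*{Step 1: The fluid phase.}
In this step we rescale so that $\rho_*=\rho_0$. Then $\cG=T-\int\Psi_p(\rho)$, where $\Psi_p(r)=\cs\rho_0^q\Phi_p(r/\rho_0)$. Choose $p'\in(p,p_*(d))\setminus\{1\}$ and let $W=\Psi_{p'}-\Psi_p$. Inequality~\eqref{eq:Phi} for $p'$ gives
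\[
\int_{\R^d}W(\rho)\leq\cG .
\]
By~\eqref{eq:mono}, the function $W(r)/r$ decreases on $(0,\rho_0)$, increases on $(\rho_0,\infty)$ and has a non-degenerate double zero at $\rho_0$. Hence $W\geq cw$. We also have $W(r)\geq cr^{\max(p',1)}$ for large $r$. Since $r-L$ is tangent to $\Psi_p$ at $\rho_0$, it follows that
\[
\Psi_p(r)-(r-L)\1(r>\delta\rho_0)\leq CW(r)\qquad\text{for all }r\geq0.
\]
Proposition~\ref{prop:master} now yields
\[
\kappa\cP(\1_\Omega)\leq T-\int_\Omega(\rho-L)\leq\cG+C\int_{\R^d}W(\rho)\leq C\cG .
\]
Thus~\eqref{eq:coer} holds and Lemma~\ref{lem:coer} applies.

\medskip

From now on $p>1$, and we return to the original units. We use the following facts from~\cite{GLN}.
\begin{itemize}
\item[(F1)] The function $J$ is subadditive, and $J(N)$ has a minimiser whenever~\eqref{eq:binding} holds. This includes $N=1$ \cite[Lem.~12, Thm.~14]{GLN}.
\item[(F2)] If $J(N)$ has a minimiser, then it has one made of the first $N$ real eigenfunctions of $H=-\Delta-\rho^{p-1}$, with eigenvalues $\mu_1\leq\dots\leq\mu_N<0$ \cite[Prop.~16]{GLN}. We always choose such a minimiser.
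\item[(F3)] Assume that $J(M)$ and $J(K)$ have minimisers, whose last eigenvalues $\mu,\mu'$ satisfy $(p-1)^2\max(|\mu|,|\mu'|)<\min(|\mu|,|\mu'|)$. Then $J(M+K)<J(M)+J(K)$ \cite[Prop.~20]{GLN}.
\end{itemize}
The essential spectrum of $H$ is $[0,\infty)$. For $j>N$ we denote by $\mu_j\leq0$ its $j$th min-max level.

\subsubsection*{Step 2: Convergence of the Fermi level.}
We claim that, along any sequence of minimisers with $N\to\infty$,
\begin{equation}\label{eq:Fermi}
\mu_{N+k}\to\es\qquad\text{for every fixed }k\geq0.
\end{equation}
Since $J(N)\leq0$, inequality~\eqref{eq:LT} and H\"older's inequality give $\int\rho^q=O(N)$. Let $\Omega=\Omega_N$ be as in (b). By interpolation, $\|\rho-\rho_*\1_\Omega\|_{L^p}^p=o(N)$. Together with (a), this shows that
\begin{equation}\label{eq:asymp}
N=\rho_*|\Omega|+o(N),\quad\int\rho^p=\rho_*^p|\Omega|+o(N),\quad T=\cs\rho_*^q|\Omega|+o(N).
\end{equation}
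In particular, $\mu_N\geq(T-\int\rho^p)/N$ is bounded.

Fix $r>0$ and a real $g\in C_c^\infty(\R^d)$ with $\int g^2=1$. Let $\Pi_r=\1\big(-\Delta<(r/\rho_0)^{2/d}\big)$, which has density $r$, and define
\[
\gamma=\int_\Omega g(\cdot-y)\,\Pi_r\,g(\cdot-y)\,\rd y .
\]
Then $0\leq\gamma\leq1$, $\rho_\gamma=r\1_\Omega*g^2$ and $\Tr(-\Delta\gamma)=(\cs r^q+r\|\nabla g\|_{L^2}^2)|\Omega|$. We have $|\rho^{p-1}-\rho_*^{p-1}\1_\Omega|\leq|\rho-\rho_*\1_\Omega|^{p-1}$. Hence H\"older's inequality, (b) and~\eqref{eq:dil} give
\[
\int\rho^{p-1}\rho_\gamma=r\rho_*^{p-1}|\Omega|+o(N).
\]
With $\mu=\mu_{N+k}$, the min-max principle implies
\[
\Tr(H-\mu)\gamma\geq\sum_{j=1}^{N+k}(\mu_j-\mu)\geq T-\int\rho^p-\mu N+k\mu_N .
\]
Let $\bar\mu$ be a limit point of $\mu_{N+k}$. Divide by $|\Omega|$, use~\eqref{eq:asymp}, and let first $N\to\infty$ and then $\|\nabla g\|_{L^2}\to0$. We find that the function $r\mapsto\cs r^q-(\rho_*^{p-1}+\bar\mu)r$ is minimal at $\rho_*$. Therefore $\bar\mu=q\cs\rho_*^{q-1}-\rho_*^{p-1}=\es$, which proves~\eqref{eq:Fermi}.

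\subsubsection*{Step 3: Binding.}
Suppose that~\eqref{eq:binding} fails for infinitely many $N$. Splitting such an $N$ repeatedly, we can write $N=\sum_iN_i$ and $J(N)=\sum_iJ(N_i)$, with at least two terms, where each $N_i$ satisfies~\eqref{eq:binding}. By (F1), each $J(N_i)$ has a minimiser and $J(N_i+N_j)=J(N_i)+J(N_j)$ for $i\neq j$. Since $p<2$, (F3) shows that the $N_i$ are distinct. The largest one, which we call $M$, therefore tends to infinity. Let $K$ be another one, so that
\begin{equation}\label{eq:split}
J(M+K)=J(M)+J(K).
\end{equation}
Along a subsequence, either $K\to\infty$ or $K$ is constant.

In the first case, the last eigenvalues of both minimisers converge to $\es<0$ by~\eqref{eq:Fermi}. Then (F3) contradicts~\eqref{eq:split}.

In the second case, \eqref{eq:Fermi} shows that the levels $\mu_{M+1},\dots,\mu_{M+K}$ of the minimiser for $J(M)$ are eventually negative eigenvalues. We add the corresponding eigenfunctions to this minimiser. By the convexity of $F_p$,
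\[
J(M+K)\leq J(M)+\sum_{k=1}^K\mu_{M+k}=J(M)+\es K+o(1).
\]
Since $J(K)>\es K$ by (a), this again contradicts~\eqref{eq:split}.\qed

\subsection{Proof of Theorem~\ref{thm:above}}

The following lemma will also be used in Section~\ref{sec:sat}.

\begin{lemma}[States which beat the Fermi gas]\label{lem:beat}
Let $0\leq\Psi(r)\leq\cs r^q$, and assume that $|\Psi(r)-\Psi(s)|\leq C|r-s|(1+r+s)^{b-1}$ for some $1\leq b<q$. Consider orthonormal systems with $N\to\infty$ and
\begin{equation}\label{eq:beat}
T-\int_{\R^d}\Psi(\rho_N)\leq-\eta N
\end{equation}
for a fixed $\eta>0$. Then $\liminf\cP(\rho_N)/N>0$. If $d=2$, then $\rho_N$ is not radial about any point for large $N$.
\end{lemma}

\begin{proof}
We write $\rho=\rho_N$. Since $\Psi(r)\leq C(r+r^b)$, it follows from~\eqref{eq:LT} and~\eqref{eq:beat} that $T+\int\rho^q=O(N)$.

\subsubsection*{Step 1: Slowly varying densities.}
Let $g\in C_c^\infty(\R^d)$ be real and even with $\int g^2=1$. We recall the coherent state bound~\cite{Lieb}
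\[
T+N\|\nabla g\|_{L^2}^2\geq\cs\int(\rho*g^2)^q .
\]
It follows from the bathtub principle in $\xi$, applied to $\sum_n|\langle u_n,g(\cdot-y)e^{i\xi\cdot}\rangle|^2\leq1$.

Suppose that $\cP(\rho)=o(N)$ along a subsequence. Then $\|\rho-\rho*g^2\|_{L^1}=o(N)$ by~\eqref{eq:dil}, and $\|\rho-\rho*g^2\|_{L^b}^b=o(N)$ by interpolation. Hence $\int\Psi(\rho)=\int\Psi(\rho*g^2)+o(N)$, and we obtain
\[
T-\int\Psi(\rho)\geq-N\|\nabla g\|_{L^2}^2-o(N).
\]
This contradicts~\eqref{eq:beat} if $\|\nabla g\|_{L^2}^2<\eta$.

\subsubsection*{Step 2: Radial densities in the plane.}
We integrate out the angle first, in the spirit of the lifting argument of~\cite{LW}. On the line, every trace-class operator $\Gamma\geq0$ of finite kinetic energy satisfies
\begin{equation}\label{eq:32}
\Tr\Big(-\frac{\rd^2}{\rd r^2}\Gamma\Big)+\frac{a^2}{12}\Tr\Gamma^3\geq a\int_\R\rho_\Gamma^2,\qquad a>0.
\end{equation}
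This is the dual form of the sharp bound $\Tr(-\rd^2/\rd r^2-V)_-^{3/2}\leq\frac3{16}\int V^2$ from~\cite{LT}. To derive it, take $V=2a\rho_\Gamma$ and use $xy\leq\frac{a^2}{12}x^3+\frac4{3a}y^{3/2}$.

Assume that $\rho$ is radial, say about the origin. Let $0\leq\chi\leq1$ be smooth, radial and supported in $\{R\leq|x|\leq e^\eps R\}$. In polar coordinates write
\[
\chi u_n=\sum_{m\in\Z}\frac{v_{n,m}(r)}{\sqrt{2\pi r}}\,e^{im\vartheta},\qquad\gamma_m=\sum_n|v_{n,m}\rangle\langle v_{n,m}|,\qquad\Gamma=\sum_m\gamma_m .
\]
Then $0\leq\gamma_m\leq1$ on $L^2(\R)$ and $\rho_\Gamma=2\pi r\chi^2\rho$.

If $0\leq\nu_m\leq1$ and $\nu=\sum\nu_m$, then $\sum m^2\nu_m\geq(\nu^3-\nu)/12$. This follows from the bathtub principle and $\int_{m-1/2}^{m+1/2}t^2\rd t=m^2+1/12$. Applying it in an eigenbasis of $\Gamma$, we get $\sum m^2\Tr\gamma_m\geq\Tr(\Gamma^3-\Gamma)/12$. With $a=e^{-\eps}/R$ in~\eqref{eq:32}, we deduce
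\begin{align*}
\sum_n\int|\nabla(\chi u_n)|^2&=\sum_m\Tr\Big(-\frac{\rd^2}{\rd r^2}+\frac{m^2-1/4}{r^2}\Big)\gamma_m\\
&\geq2\pi e^{-\eps}\int\chi^4\rho^2-\frac1{3R^2}\int\chi^2\rho .
\end{align*}

Choose a non-zero $\psi\in C_c^\infty(0,\eps)$ with $0\leq\psi\leq1$ and $\int\psi^4\geq e^{-\eps}\int\psi^2$. Apply the last bound to $\chi(x)=\psi(\log(|x|/R))$, use
\[
|\nabla(\chi u_n)|^2\leq(1+\eps)\chi^2|\nabla u_n|^2+(1+\eps^{-1})|\nabla\chi|^2|u_n|^2,
\]
and integrate over $R\geq R_0$ against $\rd R/R$. Since $\cs=2\pi$, this gives
\[
(1+\eps)T+\frac{C_\eps N}{R_0^2}\geq e^{-2\eps}\int_{|x|\geq e^\eps R_0}\Psi(\rho).
\]
The integral of $\Psi(\rho)$ over a fixed ball is $O(N^{b/2})=o(N)$, by H\"older's inequality. If $\rho$ were radial for infinitely many $N$, we could let $N\to\infty$, then $R_0\to\infty$ and then $\eps\to0$, in contradiction with~\eqref{eq:beat}.
\end{proof}

We now prove Theorem~\ref{thm:above}. The infimum $J(N)$ is unchanged if we restrict it to compactly supported functions, as one sees by truncating and orthonormalising. This is also true for $p<1$, since the new densities are at most $(1+o(1))\rho$. Hence $J$ is subadditive and $J(N)/N$ converges to its infimum. For $p>p_*(d)$ this infimum is smaller than $\es$, because~\eqref{eq:Phi} fails. Any almost minimising sequence then satisfies~\eqref{eq:beat} for large $N$, with $\Psi(r)=\max(F_p(r)+\es r,0)$. Lemma~\ref{lem:beat} applies with $b=\max(p,1)$.\qed

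\section{Application: Melting for the saturable NLS equation}\label{sec:sat}

A standard variant of the cubic equation is obtained by letting the attraction saturate at high density:
\[
\Big(-\Delta-\frac{\lambda\rho}{1+\rho}\Big)u_n=\mu_nu_n,\qquad F(r)=\lambda\big(r-\log(1+r)\big),\qquad\lambda>0.
\]
In the plane, this model goes from one phase to the other as the coupling increases.

\begin{theorem}[Phase transition in the coupling constant]
For every $d\geq2$, the saturable nonlinearity is in the fluid phase when $\lambda$ is large enough. For $d=2$ and $15\pi/4<\lambda\leq4\pi$ it is in the inhomogeneous phase.
\end{theorem}

\begin{proof}
The function to be minimised in~\eqref{eq:esc} is
\[
\cs r^{2/d}-\lambda+\lambda\frac{\log(1+r)}r .
\]
It tends to $0$ as $r\to0$ and to $+\infty$ as $r\to\infty$, and we have $\es/\lambda\to-1$ as $\lambda\to\infty$. For large $\lambda$ the infimum is therefore attained at some $\rho_*$, and $\rho_*\to\infty$. The equation for a critical point is
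\[
\frac2d\,\cs\rho_*^q=\lambda\Big(\log(1+\rho_*)-\frac{\rho_*}{1+\rho_*}\Big),
\]
so that $\lambda\rho_*^{-q}\to0$. For $r\geq\delta\rho_*$ we have
\[
F''(r)=\frac\lambda{(1+r)^2}\leq\frac\lambda{(\delta\rho_*)^q}\,r^{q-2},
\]
and Theorem~\ref{thm:main} applies when $\lambda$ is large.

Now let $d=2$ and $\lambda\leq4\pi$. Then $0\leq F(r)\leq\lambda r^2/2\leq\cs r^2$, and hence $\es=0$. The function~\eqref{eq:bump} satisfies $\int u_1^4=16/(9\pi)$. As $a\to0$, the energy of $au_1(a\,\cdot)$ is therefore
\[
a^2\Big(\frac{10}3-\frac{8\lambda}{9\pi}\Big)+O(a^4).
\]
Thus $J(1)<0$ when $\lambda>15\pi/4$. Placing $N$ truncated copies of a trial function far apart shows that $J(N)\leq NJ(1)$. We conclude by Lemma~\ref{lem:beat} with $\Psi=F$ and $b=1$.
\end{proof}

\end{document}
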